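\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.6in,9.6in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\ASM}{\mathrm{ASM}}
\newcommand{\HTSASM}{\mathrm{HTSASM}}
\newcommand{\V}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\coef}{coef}

\begin{document}
\title{Link patterns and loops of alternating sign matrices:\\ determinant formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The prefix sums of an alternating sign matrix determine a black link pattern, a white link pattern, and a number of closed loops.
We determine the joint distribution of these three statistics.
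Their generating function, viewed as an operator on link patterns, is an explicit $n\times n$ determinant in the coefficients of the Temperley--Lieb transfer matrix.
For half-turn symmetric matrices of even size, it is a product of two such determinants.
Both formulas hold for every loop weight and extend to arbitrary spectral parameters; the Razumov--Stroganov correspondence follows at loop weight~$1$.
As an application, we show that the number of $n\times n$ alternating sign matrices without closed loops is $\exp\bigl(\frac{7\zeta(3)}{4\pi^2}n^2+O(n\log n)\bigr)$.
\end{abstract}

\section{Introduction}

An \emph{alternating sign matrix (ASM)} of size $n$ is an integer $n\times n$ matrix whose row- and column-prefix sums lie in $\{0,1\}$ and whose rows and columns sum to~$1$.
Place its entries at the vertices of a square grid, and add $4n$ boundary edges so that all degrees are four.
Every edge then carries a prefix sum.
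Direct a horizontal edge east or west, and a vertical edge north or south, according as this sum is $0$ or~$1$.
We call these directions the \emph{arrows} of the ASM.
An orientation arises in this way exactly when two arrows enter each vertex, the horizontal boundary arrows point inwards, and the vertical ones point outwards.

Let $o_0$ be the orientation in which $(i,j)$ is a source for even $i+j$ and a sink for odd $i+j$.
Color an edge white if its arrow agrees with $o_0$, and black otherwise.
Each vertex meets two edges of each color, and the colors alternate along the boundary.
This is the \emph{fully packed loop configuration} of the ASM.
Number the black boundary edges $1,\dots,2n$ counterclockwise, and give each white boundary edge the number of its mirror image in the main diagonal.
A \emph{link pattern} is a non-crossing perfect matching of $\{1,\dots,2n\}$.
Every $X\in\ASM(n)$ has the following three statistics.
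\begin{enumerate}
\item The link pattern $\beta(X)$ formed by the black paths.
\item The link pattern $\gamma(X)$ formed by the white paths.
\item The number $\ell(X)$ of closed loops of either color.
\end{enumerate}
Our goal is to find their joint distribution.

\paragraph{Enumerative and polyhedral background.}
ASMs were counted by Zeilberger~\cite{Z}.
Kuperberg~\cite{K1,K2} derived this count, and those of several dihedral symmetry classes, by the method of Korepin and Izergin~\cite{Ko,I}.
The prefix-sum bounds describe the convex hull of ASMs~\cite{BK,St}, and Madarasi~\cite{M} recently described the hulls of all symmetry classes, thereby solving linear optimization over each class.
The coloring above records which prefix-sum bounds are tight at a vertex of such a hull.
We study the non-linear question of how these tight bounds are connected, for unrestricted ASMs and for half-turn symmetric ASMs (HTSASMs).

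\paragraph{Link-pattern background.}
Wieland~\cite{W} proved that the joint distribution is invariant under rotating both patterns by one label.
Razumov and Stroganov~\cite{RS1,RS2} conjectured that the distribution of $\beta$ alone is the ground state of the Temperley--Lieb Hamiltonian at loop weight~$1$.
Cantini and Sportiello proved this~\cite{CS1}, asked to what extent spectral parameters can be added, and added one~\cite{CS2}.
Di Francesco and Zinn-Justin~\cite{DZ} had matched the total weights of the two sides with all parameters.
Recent talks on work of Cantini and Sportiello~\cite{Sp} pursue a correspondence involving both colors; we give one here, without addressing the particular conjectures of those talks.
The two-color loop model is known to be integrable, by work of Dei Cont and Nienhuis~\cite{DN} and of Jacobsen and Zinn-Justin~\cite{JZ}.

\paragraph{Main contributions.}
Let $\V_n$ be the vector space spanned by the link patterns.
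Give it the bilinear form $\langle\beta,\gamma\rangle=\tau^{c}$, where $c$ is the number of cycles of $\beta\cup\gamma$, and define the operator
\[
  \cZ_n\psi=\sum_{X\in\ASM(n)}\tau^{\ell(X)}\,\langle\gamma(X),\psi\rangle\,\beta(X).
\]
The Gram matrix $G$ of the form is invertible over $\mathbb Q(\tau)$, since $\tau^{-n}G$ tends to the identity as $\tau\to\infty$.
The number of ASMs with statistics $(\beta,\gamma,\ell)$ is therefore the coefficient of $\tau^\ell$ in $(\cZ_nG^{-1})_{\beta,\gamma}$.

Draw a link pattern in a disk and surround it by a ring of $2n$ square tiles.
The \emph{inner} side of tile $k$ is attached to point $k$, and its \emph{outer} side becomes the new point $k$.
Its \emph{back} and \emph{front} sides are shared with tiles $k-1$ and $k+1$.
The tile $I$ joins inner to front and back to outer.
The tile $E$ joins inner to back and front to outer.
Replacing each closed loop by a factor $\tau$ turns a ring into an operator on $\V_n$.
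Let $T_m$ be the sum of all rings with exactly $m$ tiles $E$; thus $T_m=0$ unless $0\leq m\leq 2n$.
These operators commute.
Here $T_0=\rho$ is the rotation and $T_1=\rho H$, where $H=e_1+\dots+e_{2n}$ is the Temperley--Lieb Hamiltonian.
The generator $e_k$ joins the old points $k,k+1$ and creates a new arc $\{k,k+1\}$, with indices modulo $2n$.

\begin{theorem}\label{thm:asm}
For every $n\geq1$ and every $\tau$,
\[
  \cZ_n=\det_{0\leq i,j<n}\left(\tau T_{i-j}+T_{i-j-1}-(-1)^j\binom{j}{n-i}\tau^{i+j-n}\right),
\]
where the last term is zero if $i+j<n$.
\end{theorem}

For example, $\cZ_2=\tau^2+\tau\rho$ and $\cZ_3=\tau\rho\,(\tau\rho H+\tau^2\rho^2-2\tau^2\rho+\rho+1)$.
For $\tau=1$, summing coordinates replaces $T_m$ by $\binom{2n}{m}$, and the determinant takes the values $1,2,7,42,429,\dots$.

For the half-turn class, let $\V_n^\circ$ be spanned by the link patterns on $4n$ points that are invariant under the half-turn.
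We identify these with patterns on $2n$ points in the quotient disk, punctured at its center.
In all quotient diagrams, including those defining the form, a loop around the puncture has weight $\alpha$ and any other loop has weight $\tau$.
Rings of $2n$ tiles act on $\V_n^\circ$ as before.
Define $\cZ_n^\circ$ on $\V_n^\circ$ by summing over $\HTSASM(2n)$.
Thus an invariant loop contributes $\alpha$, and a pair of loops exchanged by the half-turn contributes~$\tau$.

\begin{theorem}\label{thm:ht}
Write $\tau=q+q^{-1}$ and $\alpha=\kappa+\kappa^{-1}$, and put $c_{i,j}=(-1)^j\binom{j}{n-1-i}\tau^{i+j+1-n}$.
For every $n\geq1$,
\[
  \cZ^\circ_n=\kappa^{-n}\rho^{n}
  \det_{0\leq i,j<n}\bigl(T_{i-j}+\kappa q^{-1}c_{i,j}\bigr)
  \det_{0\leq i,j<n}\bigl(T_{2n-i+j}+\kappa q\,c_{i,j}\bigr).
\]
\end{theorem}

Every common eigenvector of the $T_m$ is thus an eigenvector of the ASM generating function, with an explicit eigenvalue.
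At $\tau=0$ the leading eigenvalue of $\cZ_n/\tau$ factorizes, which gives the following count.

\begin{theorem}\label{thm:loopless}
Let $N_n$ be the number of $X\in\ASM(n)$ with $\ell(X)=0$, and let
$\lambda_n=\prod_{1\leq j<k\leq n-1}2\sin\frac{\pi(j+k)}{2n}$.
Then $\lambda_n\leq N_n\leq(4n)^{2n}\lambda_n$.
In particular,
\[
  \log N_n=\frac{7\zeta(3)}{4\pi^2}\,n^2+O(n\log n).
\]
\end{theorem}

The constant is $0.2131\ldots$, compared with $\log(3\sqrt3/4)=0.2616\ldots$ for all ASMs.

\paragraph{Organization of the paper.}
The rest of this section collects transfer-matrix identities and shows that $o_0$ may be replaced by orientations that admit spectral parameters.
Section~\ref{sec:det} studies a family of operator-valued determinants.
Sections~\ref{sec:asm} and~\ref{sec:ht} identify them with the two generating functions by interpolation.
Section~\ref{sec:cons} derives the consequences, and Section~\ref{sec:open} lists open problems.

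\subsection{Preliminaries}

After clearing denominators, all identities in Sections~\ref{sec:det}--\ref{sec:ht} are polynomial.
We may therefore take $q>1$ and generic real parameters.
Put $[u]=(q^u-q^{-u})/(q-q^{-1})$, so that $\tau=[2]$ and $[1-u]+\tau[u]=[1+u]$.
A function of $z$ has \emph{degree $d$} if it lies in the span of $q^{-dz},q^{(2-d)z},\dots,q^{dz}$.
Such a function is determined by its values at $d+1$ real points.
Everything in this subsection applies to both $\V_n$ and $\V_n^\circ$.

The operators $R_k(u)=[1-u]+[u]e_k$ satisfy $R_k(u)R_k(-u)=[1-u][1+u]$ and the Yang--Baxter equation
\begin{equation}\label{eq:ybe}
  R_k(u)R_{k+1}(u+v)R_k(v)=R_{k+1}(v)R_k(u+v)R_{k+1}(u).
\end{equation}
For $\xi=(\xi_1,\dots,\xi_{2n})$, the \emph{transfer matrix} $T(z)=T(z;\xi)$ is the ring whose $k$th tile is $[1-z+\xi_k]I+[z-\xi_k]E$.
We use two standard consequences of~\eqref{eq:ybe}; see, for example,~\cite{DZ}.
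First, the operators $T(z;\xi)$ with the same $\xi$ commute.
Second, $F(\xi)=T(z;\xi)$ satisfies
\begin{equation}\label{eq:exch}
  R_k(\xi_k-\xi_{k+1})\,F(\xi)=F(s_k\xi)\,R_k(\xi_k-\xi_{k+1}),
\end{equation}
where $s_k$ exchanges $\xi_k$ and $\xi_{k+1}$.

Suppose that $\xi_b=\xi_a+1$.
In $T(\xi_b)$, tile $a$ equals $E$ and tile $b$ equals $I$, so the ring falls into two strips.
The tiles $b+1,\dots,a-1$, with their two ends attached to the inner points $b$ and $a$, define a map $B:\V_n\to\V_{n-1}$.
The tiles $a+1,\dots,b-1$, whose two ends become the outer points $a$ and $b$, define a map $A:\V_{n-1}\to\V_n$.
Thus
\begin{equation}\label{eq:AB}
  T(\xi_b)=AB.
\end{equation}
A hat will indicate that $\xi_a$ and $\xi_b$ have been deleted.
The next lemma is a form of the recursion in~\cite{DZ}.

\begin{lemma}\label{lem:cut}
If $\xi_b=\xi_a+1$, then $T(z)A=[z-\xi_a][1-z+\xi_b]\,A\,\widehat T(z)$.
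In particular, $T(\xi_b)$ is annihilated by $T(\xi_b-1)$ and by $T(\xi_b+1)$.
\end{lemma}
\begin{proof}
First,  let $b=a+1$, so that $A$ inserts the arc $\{a,b\}$, and put $w=z-\xi_b$.
Tiles $a$ and $b$ are $[-w]I+[1+w]E$ and $[1-w]I+[w]E$.
The choice $(E,I)$ gives $[1+w][1-w]A\widehat T(z)$.
The other three choices have the same connectivity, and their total weight is $[w]\bigl([1+w]-[1-w]-\tau[w]\bigr)=0$.
In general, $A$ is the insertion of $\{a,a+1\}$ followed by $R_{b-1}(\xi_b-\xi_{b-1})\cdots R_{a+1}(\xi_b-\xi_{a+1})$.
Hence~\eqref{eq:exch} reduces the claim to the first case.
\end{proof}

\subsection{General reorientation framework}

A \emph{frame} is an orientation $o$ of the grid in which each vertex is a source, a sink, or a \emph{transit vertex}, meaning that both grid lines keep their direction there.
Given an ASM, color an edge white if its arrow agrees with $o$, and black otherwise.
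Each vertex meets an even number of black edges.
If it meets two, join the edges of equal color.
Otherwise it is a transit vertex, and we join the two edges entering it in $o$, as well as the two leaving it.
Label the black boundary edges counterclockwise and the white ones clockwise.
Every labeled frame then defines two link patterns and a loop count.

A face, possibly a boundary face, is \emph{alternating} if at each of its vertices its two edges both enter or both leave in $o$.
To \emph{flip} it is to reverse its edges, which gives another frame.
Such orientations and flips occur in the web calculus of~\cite{GPPSS}.
The following argument adapts gyration~\cite{W,CS1}.

\begin{lemma}\label{lem:flip}
A flip preserves the joint distribution of the three statistics.
For a boundary face, the two boundary edges have different colors, and they exchange both colors and labels.
\end{lemma}
\begin{proof}
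For a fixed ASM, the flip changes exactly the colors on the face.
Call a vertex of the face \emph{mixed} if its two face edges have different colors.
In both frames, each face edge at a mixed vertex is joined to the outside edge of its color.
At any other vertex, the face edges are joined to each other, and so are the outside edges.

On a side face, the two boundary edges have parallel arrows but opposite directions in $o$.
At a corner, exactly one boundary arrow enters, while both edges enter or both leave in $o$.
In either case their colors differ.
Close such a face by an extra mixed vertex whose outside edges carry the two labels.

The number of mixed vertices is even.
If it is zero, then the face is a closed loop in both frames.
If it is two, then in both frames these vertices are joined by one black and one white arc.
If it is four, then the face is interior and its arrows form a directed cycle.
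Reversing this cycle is an involution on such ASMs, and it restores the original coloring.
\end{proof}

Frames correspond to \emph{height functions} $\eta$ on the faces, up to a constant, with differences $\pm1$ between neighbors.
The height increases when we cross a south-going edge eastwards or an east-going edge southwards.
The alternating faces are the local extrema, and a flip at a maximum lowers it by~$2$.
Flip all global maxima repeatedly.
Eventually $\eta$ takes only two values, and from then on the frame alternates between $o_0$ and its reverse.
Thus every frame can be \emph{flattened} to $o_0$.

Each round of flattening preserves all symmetries of $\eta$.
If $\eta$ is invariant under the half-turn of a grid of even size, then a non-central face shares no vertex with its image, and the central face has zero or four mixed vertices in any HTSASM.
Hence flattening also preserves the generating function of HTSASMs.

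\paragraph{Vertex weights.}
Suppose that all vertices are transit vertices, each with a parameter $u$.
At a non-zero matrix entry both colors turn; this has weight~$1$.
Two straight strands of different colors have weight~$[u]$.
At a vertex with four edges of one color, we allow two resolutions.
The one described above has weight $[u]$, and the other non-crossing one has weight $[1-u]$.
For $u=1$ we recover the unweighted model.

View a vertex as an operator $\check R(u)$ from its entering edges to its leaving edges.
On equal colors it is $[1-u]+[u]e$.
On different colors it is $1+[u]S$, where $S$ exchanges the strands.
This is a loop form of the $R$-matrix underlying~\cite{JZ}.

\begin{lemma}\label{lem:ybe}
The operators $\check R$ satisfy~\eqref{eq:ybe}.
\end{lemma}
\begin{proof}
For three strands of one color, this is~\eqref{eq:ybe} itself.
Otherwise, the generator $e$ on the two strands of equal color commutes with every factor, so we may replace it by one of its eigenvalues $\tau,0$.
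In the basis given by the position of the third strand, the two operators become
\[
\begin{pmatrix}1&[u]&0\\ [u]&1&0\\0&0&a_u\end{pmatrix},\qquad
\begin{pmatrix}a_u&0&0\\0&1&[u]\\0&[u]&1\end{pmatrix},\qquad a_u=[1\pm u].
\]
The equation reduces to $a_ua_v=a_{u+v}+[u][v]$ and $a_v[u+v]=[u]+[v]a_{u+v}$, together with the latter identity with $u,v$ exchanged.
These hold for either sign.
\end{proof}

\section{Transfer-matrix determinants}\label{sec:det}

In this section the operators act on either $\V_n$ or $\V_n^\circ$.
Write $\xi=(y_1,\dots,y_n,x_1,\dots,x_n)$, and put $T^+(z)=T(z)$ and $T^-(z)=T(z+1)$.
For $\ep=\pm1$, define
\[
  t^\ep(z)=\frac{T^\ep(z)}{\prod_{k=1}^n[1-\ep(z-x_k)]},\qquad
  f^\ep(z)=\prod_{j=1}^n[\ep(z-y_j)-1].
\]
Let $\theta(z)$ be a scalar rational function of $q^{2z}$ that is finite at $z=0$ and $z=\pm\infty$.
For a basis $g_1,\dots,g_n$ of the functions of degree $n-1$, set
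\begin{equation}\label{eq:Lambda}
  r_i(g)=t^\ep(x_i)\,g(x_i)+\theta(x_i)f^\ep(x_i)\,g(x_i+\ep),\qquad
  \Lambda^\ep_\theta=\frac{\det\bigl(r_i(g_k)\bigr)}{\det\bigl(g_k(x_i)\bigr)}.
\end{equation}
The entries commute, the quotient does not depend on the basis, and $\Lambda^\ep_\theta$ satisfies~\eqref{eq:exch} for $1\leq k<n$.
The denominator is a constant multiple of $\prod_{i<k}[x_k-x_i]$, so it is unchanged by a common translation of the $x_i$.
Determinants of a similar shape appear for scalar domain-wall partition functions~\cite{FW} and in quantum--classical duality~\cite{GZZ}.

\begin{lemma}\label{lem:growth}
Regard $\Lambda^\ep_\theta$ as a rational function of $q^{x_n}$.
\begin{enumerate}
\item It has the parity of $n$, and its finite non-zero poles come only from $\theta(x_n)$.
\item Let $\sigma=\pm1$.
There is an operator $\omega$, independent of $\ep$ and $\theta$, such that
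\[
  \lim_{x_n\to\sigma\infty}q^{-\sigma nx_n}\Lambda^\ep_\theta
  =\bigl((q^{\sigma}\omega)^{\ep}+\theta(\sigma\infty)\bigr)\,C
\]
for some operator $C$ commuting with $\omega$.
On $\V_n$ we have $\omega=q^\sigma$, and on $\V_n^\circ$ we have $\omega+\omega^{-1}=\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under $q^{x_n}\mapsto-q^{x_n}$, both $t^\ep(x_n)$ and $f^\ep(x_n)$ are multiplied by $(-1)^n$, the other rows are unchanged, and the sign of $g$ cancels against the denominator.
There is no pole at $x_i=x_k$, where two rows coincide.
The only other possible poles are simple poles of row $i$ at $x_i=x_k+\ep$.
The residue of that row is a scalar multiple of $T^\ep(x_i)g(x_i)$.
By Lemma~\ref{lem:cut}, $T^\ep(x_i)T^\ep(x_k)=0$ there.
Thus, in the residue of the determinant, row $k$ may be replaced by a scalar multiple of $g(x_k+\ep)=g(x_i)$.
The two rows are proportional, and the residue vanishes.

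For the limit, choose $\nu$ with $\nu^2=-q^\sigma$.
We interpret $\nu^{-1}I+\nu E$ as a crossing whose back--front strand passes over the other strand.
Since $-\nu^2-\nu^{-2}=\tau$, these crossings are invariant under the second and third Reidemeister moves, by Kauffman~\cite{Ka}.
Let $\Omega_I$ and $\Omega_E$ be the rings with crossings in tiles $1,\dots,2n-1$ and with $I$ or $E$, respectively, in tile $2n$.
They carry strand $2n$ once around the disk, over all other strands, in opposite directions.
Hence they are mutually inverse.

Put $\omega=\nu^{-1}\Omega_I$.
Then $\omega+\omega^{-1}=\nu^{-1}\Omega_I+\nu\Omega_E$ is a circle lying over the whole diagram.
On $\V_n^\circ$ it shrinks to a loop around the puncture, and so equals $\alpha$.
On $\V_n$, the strand in $\Omega_I$ can be pulled across the disk, leaving one curl.
Therefore $\Omega_I=\nu^{-1}+\nu\tau$ and $\omega=q^\sigma$.

As $x_n\to\sigma\infty$, tile $k\neq2n$ of $T^\ep(x_n)$, divided by $[1-\ep(x_n-\xi_k)]$, tends to $\nu^\ep$ times a crossing.
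Consequently,
\[
  t^\ep(x_n)/f^\ep(x_n)\longrightarrow(-1)^n(\nu^{2n}\omega)^\ep=(q^{\sigma n}\omega)^\ep .
\]
Use the monomial basis in~\eqref{eq:Lambda} and expand along row $n$.
The other rows have finite limits, $f^\ep(x_n)$ has order $q^{\sigma nx_n}$, and the denominator has order $q^{\sigma(n-1)x_n}$.
Only the entry for $g(z)=q^{\sigma(n-1)z}$ contributes to the limit, and it gives the stated factor.
The operators $C$ and $\omega$ commute because they are limits of commuting operators.
\end{proof}

We next specialize $x_n=y_n+\delta$, where $\delta=\pm1$.
Take $(a,b)=(n,2n)$ in~\eqref{eq:AB} if $\delta=1$, and $(a,b)=(2n,n)$ if $\delta=-1$.
In both cases $T^\delta(x_n)=AB$.
Put
\[
  P_\delta=\prod_{j=1}^{n}[1+\delta(x_n-y_j)]\prod_{i=1}^{n-1}[1+\delta(x_i-y_n)].
\]

\begin{lemma}\label{lem:rec}
At $x_n=y_n+\delta$, we have
\[
  \Lambda^{\delta}_\theta=A\,\widehat\Lambda^{\delta}_\theta\,B
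  \qquad\text{and}\qquad
  \Lambda^{-\delta}_\theta A=-\theta(x_n)\,P_\delta\,A\,\widehat\Lambda^{-\delta}_\theta .
\]
\end{lemma}
\begin{proof}
Write $w=\ep(z-x_n)$ and $w_i=\ep(x_i-x_n)$.

First, let $\ep=\delta$.
Lemma~\ref{lem:cut} gives $t^\ep(z)A=[1+w]A\,\widehat t^{\,\ep}(z)$, while $f^\ep(z)=[w]\widehat f^\ep(z)$.
Choose $g_k=[w]\widehat g_k$ for $k<n$, and choose $g_n$ with $g_n(x_n)=1$.
The last row of the numerator is zero except for its last entry, which is
$t^\ep(x_n)=AB/\prod_{i<n}[1+w_i]$.
For $i,k<n$,
\[
  r_i(g_k)A=[w_i][1+w_i]\,A\,\widehat r_i(\widehat g_k).
\]
The denominator is $\det(\widehat g_k(x_i))\prod_{i<n}[w_i]$.
This proves the first identity.

Second, let $\ep=-\delta$.
Now $t^\ep(z)A=\frac{[w][w-2]}{[w-1]}A\,\widehat t^{\,\ep}(z)$ and $f^\ep(z)=[w-2]\widehat f^\ep(z)$.
Choose $g_k=[w-1]\widehat g_k$ for $k<n$, and choose $g_n$ with $g_n(x_n+\ep)=1$.
The image of $A$ is invariant under all entries.
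On this image, the last row is $(0,\dots,0,\theta(x_n)f^\ep(x_n))$, and for $i,k<n$,
\[
  r_i(g_k)A=[w_i][w_i-2]\,A\,\widehat r_i(\widehat g_k).
\]
Translating all $x_i$ by $\ep$ shows that the denominator is again $\det(\widehat g_k(x_i))\prod_{i<n}[w_i]$.
Finally, $f^\ep(x_n)\prod_{i<n}[w_i-2]=-P_\delta$.
\end{proof}

Put $\mathsf T^+(s)=\sum_mT_ms^m$ and $\mathsf T^-(s)=\sum_mT_{2n-m}s^m$.

\begin{lemma}\label{lem:hom}
Express $\theta$ as a power series in $s=[\ep z]/[1-\ep z]$.
Then
\[
  \lim_{\xi\to0}\Lambda^\ep_\theta
  =\det_{0\leq i,j<n}\coef_{s^i}\Bigl(s^j\,\mathsf T^\ep(s)-(-1)^j\,\theta\,s^{n-1-j}(1+\tau s)^j\Bigr).
\]
\end{lemma}
\begin{proof}
Use the basis $g_j(z)=[\ep z]^j[1-\ep z]^{n-1-j}$ with $0\leq j<n$.
At $\xi=0$, we have $t^\ep(z)=[1-\ep z]^n\mathsf T^\ep(s)$ and $f^\ep(z)=(-1)^n[1-\ep z]^n$.
Moreover,
\[
  g_j(z)=[1-\ep z]^{n-1}s^j,\qquad
  g_j(z+\ep)=[1-\ep z]^{n-1}(1+\tau s)^j(-s)^{n-1-j}.
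\]
All these functions are jointly analytic in $z$ and $\xi$ near $0$.
Remove the row factors that are powers of $[1-\ep x_i]$, which tend to~$1$, and take divided differences in $s$ in both determinants of~\eqref{eq:Lambda}.
The divided differences converge to Taylor coefficients.
\end{proof}

\section{Unrestricted alternating sign matrices (ASMs)}\label{sec:asm}

\paragraph{Frame and parameters.}
Direct all columns south and all rows west.
The top and left boundary edges are then black, and the others are white.
Give both ends of column $n+1-j$ the label $j$, and both ends of row $i$ the label $n+i$.
Assign the parameter $u=1+y_j-x_i$ to their common vertex.
Define $Z_n(\xi)$ as we defined $\cZ_n$, now summing over ASMs and their resolutions in this frame and multiplying by all vertex weights.

\begin{theorem}\label{thm:asm-inh}
With $\theta(z)=[z]/[2-z]$, we have, on $\V_n$,
\begin{equation}\label{eq:asm-inh}
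  \prod_{j=1}^n[1-y_j]\;Z_n(\xi)=\prod_{i=1}^n[2-x_i]\;\Lambda^+_\theta .
\end{equation}
\end{theorem}
\begin{proof}
We use induction on $n$, following the interpolation method of~\cite{Ko,I}.
For $n=0$ both sides are~$1$.

First, both sides have degree $n-1$ in $x_n$.
On the left, this holds because the last row of an ASM has exactly one non-zero entry.
On the right, the prefactor cancels the pole of $\theta(x_n)$, so Lemma~\ref{lem:growth} gives degree $n+1$.
Since $\theta(\sigma\infty)=-q^{2\sigma}$ and $\omega=q^\sigma$, both extreme coefficients vanish.

Second, both sides satisfy~\eqref{eq:exch} for $1\leq k<n$.
For $Z_n$, attach a vertex with parameter $y_k-y_{k+1}$ above the columns labeled $k$ and $k+1$.
Its entering edges are black, so it acts on the black pattern by $R_k(y_k-y_{k+1})$.
By Lemma~\ref{lem:ybe}, it passes through every row, exchanging the two column parameters.
At the bottom, its leaving edges are white, so it acts by the same operator on the white pattern.
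This gives~\eqref{eq:exch}, because $e_k$ is self-adjoint for the form.

Third, we claim that
\begin{equation}\label{eq:Zrec}
  Z_n=A\,Z_{n-1}\,B\qquad\text{at }x_n=y_n+1 .
\end{equation}
The bottom-left vertex has parameter $0$.
A zero entry there would be a crossing of two different colors, of weight $[0]=0$.
So this entry is $1$, and the other entries of the first column and the last row vanish.
What remains is an arbitrary ASM of size $n-1$, with the same frame.

The other vertices of the first column are entirely black, with parameters $x_n-x_i$.
Reading the column downwards from back to front, they are the tiles $[1-x_n+x_i]I+[x_n-x_i]E$.
They form a strip from black label $n$ to black label $2n$, which is $A$.
The other vertices of the last row are entirely white, with parameters $1+y_j-x_n$.
Reading the row westwards, with the bottom edges as inner sides, they are the tiles $[1-x_n+y_j]I+[x_n-y_j]E$.
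They form a strip from white label $2n$ to white label $n$, which is $B$.
This proves~\eqref{eq:Zrec}.

At $x_n=y_n+1$ we have $[2-x_n]=[1-y_n]$.
By~\eqref{eq:Zrec}, Lemma~\ref{lem:rec}, and induction, \eqref{eq:asm-inh} holds there.
The operators in~\eqref{eq:exch} are generically invertible, so it also holds at $x_n=y_j+1$ for every $j$.
These $n$ values determine both sides.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asm}]
Let $\xi\to0$ in~\eqref{eq:asm-inh}.
In Lemma~\ref{lem:hom} we have $\theta=s/(\tau+s)$.
Multiplying each of the $n$ power series by $\tau+s$ multiplies the determinant by $\tau^n$, which is the prefactor in~\eqref{eq:asm-inh}.
Hence
\[
  Z_n(0)=\det_{0\leq i,j<n}\coef_{s^i}\Bigl((\tau+s)s^j\,\mathsf T^+(s)-(-1)^js^{n-j}(1+\tau s)^j\Bigr),
\]
and this is the asserted determinant.

It remains to flatten the frame and compare labels.
The height function is invariant under the antidiagonal reflection, which takes black label $k$ to white label $k+n$.
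Flattening preserves this property.
In the frame $o_0$, the half-turn preserves colors and shifts labels by $n$.
Therefore the reflection in the main diagonal takes black label $k$ to white label $k$.
By Lemma~\ref{lem:flip}, $\cZ_n$ is thus conjugate to $Z_n(0)$ by a power of $\rho$.
Since the determinant commutes with $\rho$, the two operators are equal.
\end{proof}

\section{Half-turn symmetric ASMs (HTSASMs)}\label{sec:ht}

\paragraph{Frame and parameters.}
On the grid of size $2n$, direct the left $n$ columns south and the others north.
Direct the top $n$ rows east and the others west.
An HTSASM is determined by its left $n$ columns, called its core in~\cite{M}, and we take vertex weights only from these columns.
Give both ends of columns $n+1-j$ and $n+j$ the label $j$, and both ends of rows $n+1-i$ and $n+i$ the label $n+i$.
These are labels in the quotient disk.
In column $n+1-j$, assign the parameter $1+x_i-y_j$ to row $n+1-i$ and the parameter $1+y_j-x_i$ to row $n+i$.
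Let $Z^\circ_n(\xi)$ be the resulting operator on $\V_n^\circ$.

\begin{theorem}\label{thm:ht-inh}
For $\ep=\pm1$, let $\Lambda^\ep$ be the determinant~\eqref{eq:Lambda} with constant $\theta=-\kappa q^{-\ep}$.
Then, on $\V_n^\circ$,
\begin{equation}\label{eq:ht-inh}
  Z^\circ_n(\xi)=\kappa^{-n}\,q^{\sum_i(y_i-x_i)}\,\Lambda^+\Lambda^- .
\end{equation}
\end{theorem}
\begin{proof}
We again use induction from $n=0$.

First, both sides have degree $2n-1$ in $x_n$.
On the left, the core parts of the first and last rows contain exactly one non-zero entry between them.
On the right, Lemma~\ref{lem:growth} shows that $\Lambda^+\Lambda^-$ has degree $2n$.
Its coefficient of $q^{-2nx_n}$ has the factor
\[
  (q^{-1}\omega-\kappa q^{-1})(q\omega^{-1}-\kappa q)=1-\kappa\alpha+\kappa^2=0 .
\]
Thus $q^{-x_n}\Lambda^+\Lambda^-$ has degree $2n-1$.

Second, both sides satisfy~\eqref{eq:exch} for $1\leq k<n$.
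The argument of Section~\ref{sec:asm} applies in the quotient: Lemma~\ref{lem:ybe} moves the extra vertex through rows of either direction, and no move passes the puncture.

Third, we claim that
\begin{equation}\label{eq:htrec}
  Z^\circ_n=P_\delta\,A\,Z^\circ_{n-1}\,B\qquad\text{at }x_n=y_n+\delta .
\end{equation}
For $\delta=1$, the bottom-left entry is forced to be $1$ as before.
By symmetry, this determines the outer rows and columns.
In the lower half of the core they give the strips $A$ and $B$, exactly as in~\eqref{eq:Zrec}.
In the upper half, every vertex of the first row or column is a crossing of two different colors, and the product of these weights is $P_1$.

For $\delta=-1$, the top-left entry is forced to be $1$.
The remaining core vertices of the first row are black.
Read westwards, they are the tiles $[1-y_n+y_j]I+[y_n-y_j]E$, which form $A$, from label $2n$ to label $n$.
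The remaining vertices in the upper half of the first column are white.
Read upwards, they are the tiles $[1-y_n+x_i]I+[y_n-x_i]E$, which form $B$, from label $n$ to label $2n$.
In the lower half, the first column and last row consist of crossings of different colors, with total weight $P_{-1}$.
This proves~\eqref{eq:htrec}.

At the same specialization, Lemma~\ref{lem:rec} gives
\[
  \Lambda^{-\delta}\Lambda^{\delta}=\Lambda^{-\delta}A\widehat\Lambda^\delta B
  =\kappa q^{\delta}P_\delta\,A\,\widehat\Lambda^{-\delta}\widehat\Lambda^{\delta}B .
\]
Since $q^\delta=q^{x_n-y_n}$, induction proves~\eqref{eq:ht-inh} there.
By~\eqref{eq:exch}, it holds at all $2n$ points $x_n=y_j\pm1$, and hence identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ht}]
By Lemma~\ref{lem:hom}, $\Lambda^+$ and $\Lambda^-$ tend to the two stated determinants as $\xi\to0$.
The height function of our frame is invariant under the half-turn and under reflection in the main diagonal.
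This reflection takes black label $k$ to white label $k+n$, and it still does so after flattening.
The resulting white labels therefore differ by $n$ from those defining $\cZ_n^\circ$.
Since $\rho^{2n}=1$ and $Z_n^\circ(0)$ commutes with $\rho$, we obtain $\cZ^\circ_n=\rho^nZ_n^\circ(0)$.
\end{proof}

\section{Eigenvectors and ASMs without closed loops}\label{sec:cons}

\subsection{Eigenvectors}

For $\tau\geq0$, the matrix $H$ is non-negative and, as is well known, irreducible; its off-diagonal entries do not depend on $\tau$.
It therefore has a unique positive eigenvector $\psi_\tau$ with coordinate sum~$1$, the \emph{ground state}.
The corresponding eigenvalue is simple, so $\psi_\tau$ is an eigenvector of every $T_m$.

\begin{corollary}\label{cor:eig}
If $T_m\psi=t_m\psi$ for all $m$, then
\[
  \sum_{X\in\ASM(n)}\tau^{\ell(X)}\langle\gamma(X),\psi\rangle\,\beta(X)=\lambda\psi,
\]
where $\lambda$ is the determinant of Theorem~\ref{thm:asm} with $t_m$ in place of $T_m$.
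\end{corollary}

For $\tau=1$ and $\psi=\psi_1$, all weights on the left equal~$1$, and we recover the theorem of~\cite{CS1}.
The same argument gives a version with all spectral parameters.
At $q=e^{\mathrm i\pi/3}$, the operator $Z_n(\xi)$ sends every link pattern to one vector $\Psi(\xi)$, namely the weighted sum of black patterns in Section~\ref{sec:asm}.
By Theorem~\ref{thm:asm-inh}, $Z_n(\xi)$ commutes with $T(z)$, whose column sums are $\prod_k[1+z-\xi_k]$.
Hence $T(z)\Psi=\prod_k[1+z-\xi_k]\,\Psi$, which is the equation defining the inhomogeneous ground state of~\cite{DZ}.

\subsection{ASMs without closed loops}

Theorem~\ref{thm:loopless} is trivial for $n=1$, so let $n\geq2$.
Put $\tau=0$ and $\psi=\psi_0$.
Let $\langle\beta,\gamma\rangle'$ be $1$ if $\beta\cup\gamma$ is a single cycle and $0$ otherwise.
Write $\mathsf T^+(s)\psi=t(s)\psi$ with $t(s)=\sum_mt_ms^m$; here $t_0=1$, because $\psi$ is positive.
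Divide the identity in Theorem~\ref{thm:asm} by $\tau$, let $\tau\to0$, apply it to $\psi$, and sum the coordinates.
We obtain
\begin{equation}\label{eq:lam}
  \lambda:=\sum_{\ell(X)=0}\langle\gamma(X),\psi\rangle'
  =\det_{1\leq i,j<n}\bigl(t_{i-j-1}-(-1)^j\delta_{i+j,n}\bigr).
\end{equation}

\begin{lemma}\label{lem:compare}
Every link pattern $\gamma$ satisfies $(4n)^{-2n}\leq\langle\gamma,\psi\rangle'\leq1$.
\end{lemma}
\begin{proof}
The upper bound is clear.
The function $\phi=\langle\cdot,\psi\rangle'$ is a non-negative left eigenvector of $H$, with the same eigenvalue as $\psi$, and this eigenvalue is at most $2n$.
Thus, if $e_k\gamma=\gamma'$ is another link pattern, then $2n\psi(\gamma')\geq\psi(\gamma)$ and $2n\phi(\gamma)\geq\phi(\gamma')$.
Let $\beta_1=\{1,2\}\{3,4\}\cdots$ and $\beta_2=\rho\beta_1$.
Every pattern reaches either of these in at most $n$ such steps.
There are at most $4^n$ patterns, so $\psi(\beta_2)\geq(8n)^{-n}$.
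Since $\langle\beta_1,\beta_2\rangle'=1$, it follows that $\phi(\gamma)\geq(2n)^{-n}\phi(\beta_1)\geq(4n)^{-2n}$.
\end{proof}

The spectrum at $\tau=0$ is known from the theory of dense polymers~\cite{PRV}.
We derive the one eigenvalue that we need.

\begin{lemma}\label{lem:tree}
We have $t(s)=\prod_{k=0}^{n-1}\bigl(1+2s\sin\frac{\pi k}{n}+s^2\bigr)$.
\end{lemma}
\begin{proof}
Let $s>0$.
Since $\mathsf T^+(s)\geq\rho(1+sH)$ entrywise, $\mathsf T^+(s)$ is primitive.
By Perron--Frobenius and Lemma~\ref{lem:compare}, the $M$th root of $\langle\beta,\mathsf T^+(s)^M\gamma\rangle'$ tends to $t(s)$ for all patterns $\beta,\gamma$.

Stack $M$ rings and select alternate tile corners in a checkerboard, giving $M+1$ layers of $n$ vertices.
Each tile has one diagonal joining selected corners; keep it if the arcs of the tile do not cross it.
Close both ends of the cylinder by short arcs around the selected vertices.
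The resulting diagram is a single loop exactly when the kept diagonals form a spanning tree.
Its weight is $s^{nM}$ times the weight of this tree, where the two diagonal directions have weights $s$ and $s^{-1}$.

Fourier transformation around the cylinder splits the Laplacian into $n$ tridiagonal blocks of size $M+1$.
Put $d=s+s^{-1}$ and $\mu_\pm=d\pm2\sin(\pi k/n)$.
Block $k$ has diagonal $(d,2d,\dots,2d,d)$, and its off-diagonal entries have squared modulus $\mu_+\mu_-$.
The three-term recurrence gives its determinant as $\sin(\pi k/n)(\mu_+^M-\mu_-^M)$.
For $k=0$, the product of the non-zero eigenvalues is $(M+1)d^M$.
The matrix-tree theorem now gives $t(s)=s^n\prod_{k=0}^{n-1}\bigl(d+2\sin(\pi k/n)\bigr)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loopless}]
By~\eqref{eq:lam} and Lemma~\ref{lem:compare}, $0<\lambda\leq N_n\leq(4n)^{2n}\lambda$.
We show that $\lambda=\lambda_n$.

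Put $m=n-1$, $z_k=-\mathrm i\,e^{\mathrm i\pi k/n}$, and $p(s)=\prod_{k=1}^m(1+z_ks)$.
Then $z_{n-k}=z_k^{-1}$ and $p(s)=s^mp(1/s)$.
Lemma~\ref{lem:tree} gives $t(s)=(1+s^2)p(s)^2$.
Since $(1+s^2)p(s)p(-s)=1-(-s^2)^n$, we have $t(s)p(-s)\equiv p(s)\pmod{s^{2n}}$.

The matrix in~\eqref{eq:lam} represents the map $g\mapsto s\,g(s)t(s)+s^{m-1}g(-1/s)\bmod s^m$ on ordinary polynomials of degree less than $m$.
Multiplication by $p(-s)$ modulo $s^m$ has determinant~$1$.
Hence $\lambda$ is the determinant of $g\mapsto F\bmod s^m$, where
\[
  F(s)=s\,g(s)p(s)+s^{m-1}g(-1/s)\,p(-s).
\]
With $h(s)=s^{1-m}g(s)p(s)$, we have $s^{-m}F(s)=h(s)-h(-1/s)$.
Therefore
\[
  s^{-m}F(s)=(s+s^{-1})\,\widetilde g(s-s^{-1})
\]
for a unique polynomial $\widetilde g$ of degree less than $m$.
The map $\widetilde g\mapsto F\bmod s^m$ is antitriangular with antidiagonal entries $\pm1$, so $\lambda=|\det(g\mapsto\widetilde g)|$.

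Since $p(-z_k)=0$, evaluation at $s=z_k$ gives
$(z_k+z_k^{-1})\,\widetilde g(z_k-z_k^{-1})=z_k^{1-m}p(z_k)\,g(z_k)$.
Also, $|(z_j-z_j^{-1})-(z_k-z_k^{-1})|=|z_j-z_k|\,|1+z_jz_k|$.
Comparing the two Vandermonde determinants, we find
\[
  \lambda=\frac{\prod_{j,k}|1+z_jz_k|}{\prod_k|1+z_k^2|\,\prod_{j<k}|1+z_jz_k|}
  =\prod_{j<k}|1+z_jz_k|=\lambda_n .
\]

It remains to estimate this product.
Comparison with an integral gives
\[
  \log\lambda_n=\frac{n^2}{2}\int_0^1\!\!\int_0^1\log\Bigl(2\sin\frac{\pi(x+y)}2\Bigr)\,dx\,dy+O(n\log n).
\]
The integrand equals $-\sum_{r\geq1}\cos(r\pi(x+y))/r$.
Thus the integral is $\frac4{\pi^2}\sum_{r\text{ odd}}r^{-3}=\frac{7\zeta(3)}{2\pi^2}$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{problem}[Other symmetry classes]
Find analogues of Theorems~\ref{thm:asm} and~\ref{thm:ht} for the remaining dihedral classes, including HTSASMs of odd size.
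For the quarter-turn class, the scalar formulas of~\cite{K2} suggest Pfaffians in the operators $T_m$.
\end{problem}

\begin{problem}[Number of loops]
For $\tau>0$, Corollary~\ref{cor:eig} shows that $\sum_X\tau^{\ell(X)}$ equals the ground-state determinant up to a factor $e^{O(n)}$.
Determine its growth on the scale $n^2$, and hence the typical number of loops in a random ASM.
\end{problem}

\begin{problem}[Dilated polytopes]
The integer points of the $r$th dilation of the ASM polytope are the higher-spin ASMs of~\cite{BK}.
Does fusion of Theorem~\ref{thm:asm-inh} express the ground state of the fused loop model of~\cite{ZJ} as a sum over these points with positive weights?
\end{problem}

\end{document}
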